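\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\FF}{\mathcal F}
\newcommand{\DD}{\mathcal D}
\newcommand{\Sol}{\mathfrak S}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\hook}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Imm}{Im}

\begin{document}

\title{Shrinking Yang--Mills solitons of least entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every compact nonabelian Lie group is the structure group of a nonflat shrinking soliton of Yang--Mills flow on $\R^5$, and that for each such group there is a soliton of least entropy. Its entropy is strictly below that of the instanton. For $SU(2)$, and more generally for $Sp(N)$, we find a soliton which minimizes entropy under all compactly supported perturbations, and is therefore stable. The proofs combine a compactness theorem, valid below the entropy of the instanton, with an explicit topologically nontrivial connection whose entropy lies below this threshold.
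\end{abstract}

\maketitle

\section{Introduction}

Adapting the work of Colding and Minicozzi \cite{CM} on mean curvature flow, Kelleher and Streets \cite{KS1} proposed to study the singularities of Yang--Mills flow, $\partial_tA=-D_A^*F_A$, through the entropy of a connection on $\R^n$,
\[
\la(A)=\sup_{x_0\in\R^n,\ \tau>0}\FF_{x_0,\tau}(A),\qquad
\FF_{x_0,\tau}(A)=\tau^2(4\pi\tau)^{-\frac n2}\int_{\R^n}|F_A|^2e^{-\frac{|x-x_0|^2}{4\tau}}\,dx .
\]
Related ideas were developed by Chen and Zhang \cite{CZ}. The critical points of $\FF_{0,1}$ are the shrinking \emph{solitons}, the smooth solutions of
\begin{equation}\label{soliton}
D_A^*F_A+\tfrac x2\hook F_A=0 .
\end{equation}
Among the problems raised in \cite{KS1} are to find more solitons, to find the soliton of least entropy for a given gauge group, and to understand the stable ones.

We recall what is known. The flow exists for all time when $n\le4$, by R\aa de \cite{Rade} and Waldron \cite{Wa1}, and it can become singular when $n\ge5$, by Naito \cite{Naito}. Type I singularities are modeled on solitons \cite{Wei}; for general singularities see \cite{KS2,Wa2}. To our knowledge, all nonflat solitons found so far are built from the $SO(n)$-equivariant ones of Gastel \cite{Gastel} and Weinkove \cite{Wei}. These solve an ordinary differential equation and have structure group $SO(n)$ with $5\le n\le9$. There are none of this form for $n\geq10$ \cite{BW}. The explicit examples are stable under equivariant perturbations \cite{DS,GS}, and Greilhuber and Wallauch \cite{GW} recently proved mode stability without symmetry for the one on $\R^5$. In particular, no soliton was known with structure group $SU(2)$ or $SU(3)$, and it was not known for any group that a soliton of least entropy exists.

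Let $G$ be a compact connected Lie group. We normalize norms as in \S\ref{conv}, so that the product of the basic instanton on $\R^4$ with a line has entropy $\frac14$.

\begin{thm}\label{least}
For every nonabelian $G$ there is a nonflat $G$-soliton on $\R^5$ whose entropy is least among all nonflat $G$-solitons on $\R^5$. It is asymptotically conical, and its entropy is strictly less than $\frac14$.
\end{thm}

This determines all dimensions and groups in which solitons occur.

\begin{cor}\label{which}
There is a nonflat $G$-soliton of finite entropy on $\R^n$ if and only if $n\ge5$ and $G$ is nonabelian.
\end{cor}

We turn to stability. A connection on $\R^5$ which is flat outside a compact set extends to a bundle over $S^5$, and so defines an element of $\pi_4(G)$. We call it \emph{essential} if this element is nonzero. Recall that $Sp(1)=SU(2)$, and that $\pi_4(Sp(N))=\mathbb Z_2$ for all $N\ge1$.

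\begin{thm}\label{stable}
Let $G=Sp(N)$, $N\ge1$. There is a nonflat, asymptotically conical $G$-soliton $B_*$ on $\R^5$, with $\la(B_*)<\frac14$, such that
\begin{enumerate}
\item[(a)] $\la(B_*+b)\ge\la(B_*)$ for every smooth compactly supported $\mathfrak g$-valued one-form $b$;
\item[(b)] $\la(A)\geq\la(B_*)$ for every essential connection $A$.
\end{enumerate}
In particular $B_*$ is entropy stable and $\FF$-stable as a $G$-connection.
\end{thm}

No smallness of $b$ is assumed in (a). Statement (b) is a counterpart of the entropy lower bound for closed hypersurfaces \cite{CIMW,BeW1}, with $B_*$ in the role of the round sphere. The significance of the number $\frac14$ comes from the following regularity theorem. The density $\Theta$ is defined in \S\ref{mono}.

\begin{thm}\label{typeI}
Let $A(t)$, $0\le t<T$, solve Yang--Mills flow on a $G$-bundle over the torus $T^5=\R^5/\mathbb Z^5$, and let $(x_0,T)$ be a singular point with $\Theta(x_0,T)<\frac14$. Then
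\[
|F|(x,t)\le \frac{C}{|x-x_0|^2+T-t}
\]
near $(x_0,T)$. Every sequence of parabolic blowups at $(x_0,T)$ subconverges smoothly to the flow of a nonflat, asymptotically conical soliton of entropy $\Theta(x_0,T)$.

For $G=SU(2)$ there is a nonempty open set of initial connections whose flows become singular in finite time and have only singular points of this kind.
\end{thm}

The proofs have three parts. First, Tian's analysis of bubbling \cite{Tian} and the sharp gap theorem of Gursky, Kelleher and Streets \cite{GKS} show that no compactness is lost below entropy $\frac14$. This is in the spirit of the low entropy theory of Bernstein and Wang \cite{BeW2}.

Second, we construct an essential $SU(2)$-connection of entropy less than $\frac14$. This is the main step. The connection is close to a family of instantons along a line, whose size grows linearly at both ends and whose frames turn through the nontrivial loop in $SO(3)$. At large scales it resembles the cone over an instanton and an anti-instanton at antipodal points of $S^4$. The strict inequality at these scales comes from the attraction between the two, an effect exploited by Taubes \cite{Taubes}. As in \cite{Naito}, the topology then forces the flow to become singular.

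Third, if no soliton satisfied (a), every singularity could be removed by modifications which lower the density. We show that this process would terminate, contradicting the topology. Piecewise flows of this kind were introduced in \cite{CM}; see also the density drop argument of \cite{CCMS}.

The method does not give formulas for the solitons. We do not prove that they are unique, nor that the solitons of Theorems \ref{least} and \ref{stable} coincide.

The paper is arranged as follows. In \S\ref{back} we collect the facts we use about the $\FF$-functional. In \S\ref{small} we prove the compactness results and the first part of Theorem \ref{typeI}. The essential connection is constructed in \S\ref{twist}. In \S\ref{mini} we produce entropy minimizers and complete the proofs.

\section{The $\FF$-functional and entropy}\label{back}

\subsection{Conventions}\label{conv}
For nonabelian $G$ we fix an invariant inner product on $\mathfrak g$, scaled so that
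\begin{equation}\label{bracket}
\max\{|[X,Y]| : |X|=|Y|=1\}=2 .
\end{equation}
For $Sp(1)$ this is the usual norm on the imaginary quaternions $\Imm\HH$. In general a root of greatest length determines an isometric embedding of Lie algebras $\Imm\HH\subset\mathfrak g$, which for $Sp(N)$ is the standard one. We set $|F|^2=\sum_{i<j}|F_{ij}|^2$. The basic instanton on $\R^4$ then has energy $\int|F|^2=4\pi^2$.

Convergence of connections is always modulo gauge. From now on $n=5$, and connections over $T^5$ are lifted to $\R^5$ when computing $\FF$. Let $K_{x_0,\tau}=(4\pi\tau)^{-5/2}e^{-|x-x_0|^2/4\tau}$ and
\[
\DD_{x_0,\tau}(A)=2\tau^3\int\Big|D^*F+\frac{x-x_0}{2\tau}\hook F\Big|^2K_{x_0,\tau}\,dx .
\]
Both $\FF$ and $\DD$ are invariant when $A$ and $(x_0,\tau)$ are translated or parabolically rescaled together. Comparing Gaussians gives
\begin{gather}
\int_{B_r(x_0)}|F|^2\le Cr\,\FF_{x_0,r^2}(A),\label{morrey}\\
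\tau^2\int_{|x-x_0|\ge\rho}|F|^2K_{x_0,\tau}\le (\sigma/\tau)^{1/2}e^{-\rho^2/8\tau}\FF_{x_0,\sigma}(A)\qquad(\sigma\ge2\tau).\label{tail}
\end{gather}

\subsection{Monotonicity and regularity}\label{mono}
For a solution of the flow which is periodic or has bounded entropy, Hamilton's formula \cite{Ham} reads
\begin{equation}\label{ham}
\frac{d}{dt}\FF_{x_0,T-t}(A(t))=-\frac{1}{T-t}\DD_{x_0,T-t}(A(t)).
\end{equation}
The limit of $\FF_{x_0,T-t}(A(t))$ as $t\to T$ is the \emph{density} $\Theta(x_0,T)$. For such solutions we use the following theorem; see \cite{HT} and \cite[Lemma 2.2]{Wa2}.

\begin{thm}\label{epsreg}
There are $\eps_0\in(0,\frac14)$ and $C$ with the following property. If $A(t)$ is a solution on $[t_0-\tau,t_0)$ with $\FF_{x_0,\tau}(A(t_0-\tau))\le\eps_0$ and $\FF_{x_0,4\tau}(A(t_0-\tau))\le1$, then $|F|\le C/\tau$ on $B_{\sqrt\tau/2}(x_0)\times[t_0-\tau/2,t_0)$.
\end{thm}

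A point $(x_0,T)$ is \emph{singular} if $|F|$ is unbounded near it. By \eqref{ham} and Theorem \ref{epsreg}, singular points have density at least $\eps_0$. Local curvature bounds imply local bounds for all covariant derivatives of the curvature, and hence smooth subconvergence of solutions \cite{Wei,Wa2}. On $T^5$, a solution continues for as long as its curvature is bounded.

A soliton $B$, written in radial gauge, generates the self-similar solution $B(x,t)=|t|^{-1/2}B(x/|t|^{1/2})$ for $t<0$, which we denote by $B(t)$. Conversely, a solution on $(-\infty,0)$ with $\DD_{0,-t}\equiv0$ is gauge equivalent to one of this form \cite{Wei}. A soliton of finite entropy on $\R^n$ satisfies \cite[\S3]{KS1}
\begin{equation}\label{poho}
\int\big(\tfrac12|x|^2+4-n\big)|F|^2e^{-|x|^2/4}\,dx=0 .
\end{equation}

\begin{lemma}\label{basic}
Let $B$ be a soliton of finite entropy on $\R^5$. Then $\la(B)=\FF_{0,1}(B)$. If $B$ is not flat, then $\la(B)\ge\eps_0$ and $B$ is not cylindrical, that is, $e\hook F_B\not\equiv0$ for every unit vector $e$.
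\end{lemma}

\begin{proof}
By \eqref{ham}, $\FF_{x_0,\tau}(B)\le\FF_{x_0,\tau+s-1}(B(-s))=\FF_{x_0/\sqrt s,\,(\tau+s-1)/s}(B)$ for $s>1$. The right side tends to $\FF_{0,1}(B)$ as $s\to\infty$. If $B$ is not flat then $(0,0)$ is singular, so $\la(B)\geq\eps_0$. If $e\hook F\equiv0$, the Bianchi identity shows that $|F|$ is constant in the direction $e$. Then $\int((x\cdot e)^2-2)|F|^2K_{0,1}=0$, and \eqref{poho} gives $\int(|x|^2-(x\cdot e)^2)|F|^2K_{0,1}=0$. So $F\equiv0$.
\end{proof}

\subsection{The four-dimensional gap theorem}

\begin{thm}[\cite{GKS}]\label{gap}
For a Yang--Mills $G$-connection on the round $S^4$, each of $\int|F^+|^2$ and $\int|F^-|^2$ is either zero or at least $4\pi^2$.
\end{thm}

We recall the argument, to check the constant in our normalization. The cubic term in the Bochner formula for $F^\pm$ is a multiple of $\langle[F_1,F_2],F_3\rangle$, where the $F_a$ are the three components of $F^\pm$. By \eqref{bracket} it is at most $\gamma|F^\pm|^3$, with equality for the basic instanton. The latter has parallel curvature and $|F|^2=\frac32$ on the unit sphere, so $\gamma=4\sqrt{2/3}$. By the refined Kato inequality, $v=|F^\pm|^{1/2}$ satisfies $-\Delta v+2v\le\frac\gamma2v^3$ weakly. The sharp Sobolev inequality $2|S^4|^{1/2}\|v\|_{L^4}^2\le\int(|\nabla v|^2+2v^2)$ then gives $v\equiv0$ or $\|F^\pm\|_{L^2}\ge2\pi$.

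\section{Solitons of small entropy}\label{small}

Throughout this section $\theta<\frac14$, and $\Sol_\theta$ is the set of $G$-solitons on $\R^5$ with entropy at most $\theta$.

\subsection{A Liouville theorem}

\begin{prop}\label{liou}
A smooth Yang--Mills connection $A$ on $\R^5$ with $\la(A)<\frac14$ is flat.
\end{prop}

\begin{proof}
Let $A_j$ be a sequence of blowdowns of $A$. By \eqref{morrey} we may assume that $|F_j|^2dx$ converges to a measure $\mu$ with $\mu(B_r(x))\le Cr$. By Price's formula \cite{Price}, the bounded quantity $r^{-1}\int_{B_r}|F_A|^2$ is nondecreasing, and $x\hook F_j\to0$ in $L^2_{\rm loc}(\R^5\setminus\{0\})$. For $\phi\in C_c^\infty(\R^5\setminus\{0\})$, stationarity with respect to the vector field $\phi x$ gives
\[
\int(\phi+x\cdot\nabla\phi)|F_j|^2=2\int\langle x\hook F_j,\nabla\phi\hook F_j\rangle\longrightarrow0 .
\]
Hence $\mu$ is homogeneous of degree one.

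We use two results of Tian \cite[\S3.1 and Proposition 4.1.1]{Tian}. A subsequence of $A_j$ converges smoothly away from the closed set $\Sigma$ where $\mu$ has positive one-dimensional density. Near $\mathcal H^1$-almost every point of $\Sigma$, suitable rescalings of $A_j$ converge smoothly to the product of a line with a nonflat Yang--Mills connection of finite energy $E$ on $\R^4$. This product has entropy $E/16\pi^2$, and $E\ge4\pi^2$ by removal of singularities \cite{U1} and Theorem \ref{gap}. Since entropy is scale invariant and lower semicontinuous, no such limit can occur. So $\mathcal H^1(\Sigma)=0$. As $\Sigma$ is a cone, $\Sigma\subset\{0\}$.

The limit on $\R^5\setminus\{0\}$ is therefore the cone over a smooth Yang--Mills connection on $S^4$. Its bundle is trivial, because the bundle of $A_j$ extends over the ball. Thus $\int_{S^4}|F^+|^2=\int_{S^4}|F^-|^2$. The value of $\FF_{0,1}$ on the cone is $\frac1{32\pi^2}\int_{S^4}|F|^2$, and this is less than $\frac14$. Theorem \ref{gap} now shows that the cone is flat. Hence $\mu=0$, and $A$ is flat by monotonicity.
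\end{proof}

\subsection{Compactness}

\begin{defn}
A connection $A$ on $\R^5$ is \emph{$(\theta,L)$-bounded} if $\FF_{x,\tau}(A)\le\theta$ whenever $|x|^2+\tau\le L$.
\end{defn}

The next lemma is a Palais--Smale condition. It uses the fact that an $L^2$ bound for $D^*F$ is subcritical in dimension five.

\begin{lemma}\label{PS}
Let $A_j$ be smooth $(\theta,L_j)$-bounded connections, where $L_j\to\infty$.
\begin{enumerate}
\item[(a)] If $\DD_{0,1}(A_j)\le1$, then $F_j$ is bounded in $L^3_{\rm loc}$.
\item[(b)] If $\DD_{0,1}(A_j)\to0$, then along a subsequence $|F_j|\to|F_B|$ in $L^3_{\rm loc}$ for some $B\in\Sol_\theta$. Moreover $\FF_{x,\tau}(A_j)\to\FF_{x,\tau}(B)$ locally uniformly on $\R^5\times(0,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider first any sequence with $F_j$ bounded in $L^3_{\rm loc}$ and $D^*F_j$ bounded in $L^2_{\rm loc}$. By Uhlenbeck's theorem \cite{U2,Weh}, a subsequence converges weakly in $W^{1,3}_{\rm loc}$. The Weitzenb\"ock formula gives, for a cutoff function $\chi$,
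\[
\int\chi^2|\nabla F_j|^2\le C\int\big(\chi^2|D^*F_j|^2+\chi^2|F_j|^3+|\nabla\chi|^2|F_j|^2\big).
\]
Since $W^{1,3}_{\rm loc}\subset L^6_{\rm loc}$, the curvatures are bounded in $W^{1,2}_{\rm loc}$ in these gauges. They therefore converge strongly in $L^3_{\rm loc}$, because $3<\frac{10}3$.

(a) The hypothesis and \eqref{morrey} bound $D^*F_j$ in $L^2_{\rm loc}$. Let $s_j(x)$ be the largest $s\le1$ with $s\int_{B_s(x)}|F_j|^3\le1$. This is a positive Lipschitz function, and it suffices to bound it from below on each ball $B_\rho$. Suppose that this fails along a subsequence. Let $x_j\in B_{\rho+1}$ maximize $(\rho+1-|x|)/s_j(x)$, and put $\sigma_j=s_j(x_j)$ and $d_j=\rho+1-|x_j|$. Then $\sigma_j\to0$, $d_j/\sigma_j\to\infty$, and $s_j\ge\sigma_j/2$ on $B_{d_j/2}(x_j)$.

Rescale about $x_j$ by the factor $\sigma_j^{-1}$. The new curvatures are bounded in $L^3_{\rm loc}$ and satisfy $\int_{B_1}|F|^3=1$. The integral $\int|D^*F|^2$ is multiplied by $\sigma_j$, so it tends to zero locally. By the first paragraph we obtain a nonflat weak Yang--Mills connection of class $W^{1,3}_{\rm loc}$ on $\R^5$, with entropy at most $\theta$. It is smooth in a suitable gauge \cite{Weh}. This contradicts Proposition \ref{liou}.

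(b) By (a) and the first paragraph there is a limit $B$, which solves \eqref{soliton} weakly. This is the Yang--Mills equation for the metric $e^{-|x|^2/2}dx^2$ \cite[\S2]{KS1}, so $B$ is smooth in a suitable gauge. The Gaussian integrals converge by \eqref{tail}.
\end{proof}

\begin{prop}\label{conv-flows}
Let $A_j(t)$, $-L_j\le t<0$, be solutions as in \S\ref{mono} whose time slices are $(\theta,L_j)$-bounded, where $L_j\to\infty$. Suppose that $\int_I\DD_{0,-t}(A_j(t))\,dt\to0$ for every compact interval $I\subset(-\infty,0)$. Then there are $B\in\Sol_\theta$ and a subsequence with the following properties.
\begin{enumerate}
\item[(a)] $A_j(t)\to B(t)$ smoothly on compact subsets of $\R^5\times(-\infty,0)$.
\item[(b)] $B(t)$ converges smoothly on $\R^5\setminus\{0\}$, as $t\to0$, to a cone $B(0)$. The convergence $|F_j|\to|F_B|$ is uniform on bounded subsets of $\R^5\times(-\infty,0)$ which stay away from $(0,0)$.
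\item[(c)] If $t_j\to0$ and $|x_j|^2+\tau_j=1$, then $\limsup\FF_{x_j,\tau_j}(A_j(t_j))\le\la(B(0))$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Fix a ball and a compact interval $I\subset(-\infty,0)$. Call $s\in I$ good for $A_j$ if $\DD_{0,-s}(A_j(s))\le1$. By Lemma \ref{PS}(a), at good times the curvatures have a uniform $L^3$ bound on the doubled ball. H\"older's inequality and \eqref{tail} then give $\FF_{x,\tau}(A_j(s))\le C\tau^{1/3}$ for $x$ in the ball and $\tau\le1$. Fix $\tau$ so small that this is at most $\eps_0$. For large $j$, every subinterval of $I$ of length $\tau/8$ contains a good time. Theorem \ref{epsreg} now bounds the curvature on compact subsets of $\R^5\times(-\infty,0)$. A subsequence converges smoothly, and the limit has $\DD_{0,-t}\equiv0$ and entropy at most $\theta$.

(b) Let $x_0\ne0$. By \eqref{ham}, part (a) applies to the blowups of $B(t)$ at $(x_0,0)$ by factors $r^{-1}\to\infty$. These satisfy
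\[
D^*F=\frac{r^{-1}x_0+x}{2t}\hook F .
\]
So the limiting soliton has $x_0\hook F=0$, and is flat by Lemma \ref{basic}. Hence $\FF_{x_0,\tau}(B(-\tau))<\eps_0$ for some $\tau>0$, and the same holds for $A_j$ when $j$ is large. Theorem \ref{epsreg} and the derivative estimates give uniform bounds near $(x_0,0)$, which proves (b). The limit $B(0)$ is a cone by self-similarity.

(c) Pass to a subsequence along which $(x_j,\tau_j)$ converges. If $\tau_j\to0$, the curvature is bounded near $x_j$, and $\FF_{x_j,\tau_j}\to0$ by \eqref{tail}. Otherwise the claim follows from (b), using \eqref{morrey} near the origin and \eqref{tail} near infinity.
\end{proof}

Applying this to the flows of solitons, and using Lemma \ref{basic}, we obtain the following.

\begin{cor}\label{compact}
The set $\Sol_\theta$ and its subset of nonflat solitons are compact in $C^\infty_{\rm loc}$, and $\la$ is continuous on them. Every $B\in\Sol_\theta$ is asymptotic to a cone which is smooth away from its vertex, and
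\begin{equation}\label{decay}
|F_{B(t)}|(x)\le \frac{C_\theta}{|x|^2+|t|}.
\end{equation}
\end{cor}

\begin{proof}[Proof of Theorem \ref{typeI}, first part]
Fix $\theta$ with $\Theta(x_0,T)<\theta<\frac14$, and $t_0$ with $\FF_{x_0,T-t_0}(A(t_0))<\theta$. By continuity and \eqref{ham}, we have $\FF_{x,\tau}(A(t))\le\theta$ whenever $t\ge t_0$ and $(x,t+\tau)$ is close to $(x_0,T)$. Together with \eqref{ham}, this shows that Proposition \ref{conv-flows} applies to every sequence of blowups at $(x_0,T)$. Each limit has entropy $\FF_{0,1}(B)=\Theta(x_0,T)\ge\eps_0$. If the curvature estimate failed along a sequence $(x_j,t_j)\to(x_0,T)$, blowing up at the scales $(|x_j-x_0|^2+T-t_j)^{1/2}$ would contradict Proposition \ref{conv-flows}(b).
\end{proof}

\section{An essential connection of small entropy}\label{twist}

The goal of this section is the following statement.

\begin{thm}\label{test}
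There is a smooth essential $Sp(1)$-connection on $\R^5$ with entropy less than $\frac14$.
\end{thm}

\subsection{The ansatz}
Write $x=(z,y)\in\HH\times\R$, $r=|z|$ and $u=z/r$. Let
\[
\vartheta=u^{-1}du=\sigma_1\mathbf i+\sigma_2\mathbf j+\sigma_3\mathbf k,\qquad\zeta=\sigma_2+\mathbf i\sigma_3 ,
\]
and identify $\mathbb C$ with $\R+\R\mathbf i$. The forms $r\sigma_1,r\sigma_2,r\sigma_3$ are orthonormal, and $d\sigma_1=-2\sigma_2\wedge\sigma_3$, $d\zeta=-2\mathbf i\sigma_1\wedge\zeta$. Given a real function $a$, a complex function $\psi$ and a real one-form $\alpha$ on the $(r,y)$ half-plane, the connection $A=(a\sigma_1+\alpha)\mathbf i+\psi\zeta\mathbf j$ has curvature
\[
F=\big(da\wedge\sigma_1+d\alpha+2(|\psi|^2-a)\sigma_2\wedge\sigma_3\big)\mathbf i+\big(D\psi+2\mathbf i(a-1)\psi\sigma_1\big)\wedge\zeta\mathbf j,
\]
where $D\psi=d\psi+2\mathbf i\alpha\psi$. Hence
\begin{equation}\label{density}
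|F|^2=|d\alpha|^2+\frac{|da|^2+2|D\psi|^2}{r^2}+\frac{4(a-|\psi|^2)^2+8(1-a)^2|\psi|^2}{r^4}.
\end{equation}

Let $\eta\in(0,1]$ and $\beta\ge0$ be smooth functions of $|x|^2$. Set
\[
q=\sqrt{2\eta}\,(y+\mathbf i\beta)=|q|e^{\mathbf i\varphi},\qquad Q=r^2+|q|^2,\qquad f=\frac{r^2}Q,\qquad g=\frac{|q|^2}{Q}=1-f,
\]
with $0\le\varphi\le\pi$, and let $v=ue^{-\mathbf i\varphi}$. We define
\begin{equation}\label{ansatz}
A[\eta,\beta]=g\,v^{-1}dv+\eta f\,\vartheta .
\end{equation}
This is of the above form, with $a=g+\eta f$, $\psi=ge^{2\mathbf i\varphi}+\eta f$ and $\alpha=-g\,d\varphi$. It is smooth where $r>0$, because $ge^{2\mathbf i\varphi}=q^2/Q$ and $g\,d\varphi$ is the imaginary part of $\bar q\,dq/Q$. Near a point of the axis $\{r=0\}$ where $q\ne0$, the gauge transformation $v$ turns it into
\[
-f\,dv\,v^{-1}+\eta f\,v\vartheta v^{-1}.
\]
This extends across the axis as a Lipschitz form, since its coefficients are sums of smooth functions times homogeneous functions of $z$ of degree at least one. We always extend the bundle over the axis in this way. Direct computation gives
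\begin{equation}\label{pieces}
\begin{gathered}
1-a=(1-\eta)f,\qquad|\psi|^2=a^2-4\eta fg\sin^2\varphi,\qquad d\alpha=-dg\wedge d\varphi,\\
da=(1-\eta)\,dg+f\,d\eta,\qquad D\psi=(e^{2\mathbf i\varphi}-\eta)(dg+2\mathbf ifg\,d\varphi)+f\,d\eta,\\
dg+2\mathbf ifg\,d\varphi=2fg\Big(\frac{dq}q-\frac{dr}r\Big).
\end{gathered}
\end{equation}

\subsection{Constant parameters}
Let $\eta$ be constant and let $\beta\equiv0$ or $\beta\equiv1$. The connection $A[\eta,0]$ is a cone, singular at the origin. Put
\[
Y^2=y^2+\beta^2,\qquad\nu=\frac{r^2}{Y^2},\qquad s=\sin^2\varphi=\frac{\beta^2}{Y^2}.
\]
Then $g=2\eta/(2\eta+\nu)$ and $g\nu=2\eta f$. From \eqref{pieces} we find $|e^{2\mathbf i\varphi}-\eta|^2=(1-\eta)^2+4\eta s$ and
\[
r^2|dg|^2=4f^2g^2(1+\nu-\nu s),\quad r^2|dg+2\mathbf ifg\,d\varphi|^2=4f^2g^2(1+\nu),\quad r^4|d\alpha|^2=4f^2g^2\nu s .
\]
Substitution in \eqref{density} yields the exact formula
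\begin{equation}\label{exact}
r^4|F|^2=P(\nu)+\eta s f^2g\,R,
\end{equation}
where
\begin{align*}
P&=12(1-\eta)^2f^2\big(a^2+g^2(1+\nu)\big),\\
R&=32g+8\eta(10-\eta)f+32(1-\eta)(2a-1)+64\eta sg=32(3g-1)+O(\eta).
\end{align*}

\begin{lemma}\label{axis}
If $\beta=0$, or if $\beta=1$ and $\eta$ is small, then $|F|^2$ is a nonincreasing function of $r$ for each $y$. Consequently the supremum defining the entropy may be taken over centers on the axis.
\end{lemma}

\begin{proof}
By \eqref{exact}, and since $a=\eta+(1-\eta)g$,
\[
Q^2|F|^2=12(1-\eta)^2\big((\eta+(1-\eta)g)^2+g^2+2\eta g(1-g)\big)+\eta sgR .
\]
For fixed $y$ this is a quadratic polynomial in $g$. If $s=0$, it is nondecreasing on $[0,1]$. If $\eta$ is small, the coefficients of $g$ and $g^2$ are $\eta(48-32s+O(\eta))$ and $24+O(\eta)$, and both are positive. As $g$ and $Q^{-2}$ decrease with $r$, the first claim follows. The convolution of two radially nonincreasing functions on $\R^4$ is largest at the origin, which gives the second.
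\end{proof}

For $x_0=(0,y_0)$, let $\mathbb E$ denote integration in $y$ against the Gaussian probability measure of mean $y_0$ and variance $2\tau$. Then
\begin{equation}\label{slices}
\FF_{x_0,\tau}=\frac1{16}\,\mathbb E\int_0^\infty r^4|F|^2\,e^{-\nu Y^2/4\tau}\,\frac{d\nu}\nu ,
\qquad \mathbb E\,e^{-\nu y^2/4\tau}\le\frac1{\sqrt{1+\nu}} .
\end{equation}

\begin{lemma}\label{cones}
For $0<\eta\le1$,
\[
\la(A[\eta,0])\le m(\eta):=\frac1{16}\int_0^\infty\frac{P(\nu)\,d\nu}{\nu\sqrt{1+\nu}}\le\frac{1-\eta^2}4 .
\]
\end{lemma}

\begin{proof}
The first inequality follows from Lemma \ref{axis} and \eqref{slices}. For the second, substitute $\nu=\sinh^{-2}\xi$, so that $m(\eta)=\frac18\int_0^\infty P\,d\xi$. The function $a$ increases from $\eta$ to $1$, with $a_\xi=2(1-\eta)fg\coth\xi$. Hence
\[
P=3a_\xi^2+12a^2(1-a)^2=3\big(a_\xi-2a(1-a)\big)^2+12a(1-a)a_\xi .
\]
Since $g=2\eta f\sinh^2\xi$,
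\[
a_\xi-2a(1-a)=2(1-\eta)f\big(g(\coth\xi-1)-\eta f\big)=-2\eta(1-\eta)f^2e^{-2\xi}.
\]
Therefore
\[
8m(\eta)\le3\eta^2(1-\eta)^2+2(1-3\eta^2+2\eta^3)=2(1-\eta^2)-\eta^2(1-\eta)(1+3\eta).\qedhere
\]
\end{proof}

\begin{lemma}\label{core}
If $\eta>0$ is small enough, then $\la(A[\eta,1])\le\frac14-\frac18\eta^2$.
\end{lemma}

\begin{proof}
Constants in this proof are independent of $\eta$, $y_0$ and $\tau$. Let $I$ and $J$ be the contributions to \eqref{slices} of the two terms in \eqref{exact}. We have $Y^2=y^2+1$, and $P$ is bounded below by a positive constant on $\eta\le\nu\le2\eta$. So for some $c>0$,
\begin{equation}\label{gain}
I\le\frac1{16}\int_0^\infty\frac{P\,e^{-\nu/4\tau}}{\nu\sqrt{1+\nu}}\,d\nu\le\frac{1-\eta^2}4-c\min\Big\{1,\frac\eta\tau\Big\}.
\end{equation}
Since $d\nu/\nu=df/(fg)$, we have $\int f^2g\,d\nu/\nu=\frac12$. Hence $J\le C\eta$, and the required bound follows if $\tau\le\eta$.

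For $\tau\ge\eta$ we use a cancellation in $J$. Its leading term is an exact derivative:
\[
f^2g(3g-1)\frac{d\nu}\nu=f(2-3f)\,df=d(f^2g).
\]
Put $k=Y^2/4\tau$. Integrating by parts and using $g\le\sqrt{\eta/\nu}$, we get
\[
\int_0^\infty e^{-k\nu}\,d(f^2g)=k\int_0^\infty f^2g\,e^{-k\nu}\,d\nu\le\sqrt{\pi\eta k}.
\]
As $s=Y^{-2}$, it follows that
\[
J\le C\,\mathbb E\Big[\eta^{3/2}\sqrt{s/\tau}+\eta^2s\Big]\le\frac c2\,\frac\eta\tau+C\eta^2\,\mathbb E s .
\]
Finally $\mathbb Es\le(4\pi\tau)^{-1/2}\int(1+y^2)^{-1}dy\le\tau^{-1/2}$, so the last term is at most $\frac18\eta^2+C\eta^2/\tau$. For small $\eta$ we conclude that $J\le c\,\eta/\tau+\frac18\eta^2$. Now add \eqref{gain}.
\end{proof}

\subsection{Closing up at infinity}

\begin{proof}[Proof of Theorem \ref{test}]
Fix $\eta_0$ as in Lemma \ref{core}. Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $A_j=A[\eta_j,\beta_j]$, where
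\[
\beta_j=1-\chi\big(j^{-1}\log|x|\big),\qquad\eta_j=\eta_0+(1-\eta_0)\chi\big(j^{-1}\log|x|-1\big).
\]
Here $q\ne0$ on the whole axis, so $A_j$ is a Lipschitz connection on $\R^5$. It equals $A[\eta_0,1]$ for $|x|\le e^j$. For $|x|\ge e^{3j}$ it equals $\vartheta=u^{-1}du$, and so is flat there.

\emph{The entropy.} The quantities $|dq|$ and $|x||d\eta_j|$ are bounded uniformly in $j$, and $Q\ge c(1+|x|^2)$. By \eqref{density} and \eqref{pieces},
\begin{equation}\label{dom}
|F_{A_j}|\le C/Q\le C(1+|x|)^{-2}.
\end{equation}
Let $(x_j,\tau_j)$ be any sequence, put $\rho_j=1+|x_j|+\sqrt{\tau_j}$, and pass to a subsequence. If $\tau_j/\rho_j^2\to0$, then $\FF_{x_j,\tau_j}(A_j)\to0$ by \eqref{dom}. Otherwise we may assume that $\tau_j/\rho_j^2$ is bounded below, and there are two cases.

If $\rho_j$ is bounded, dominated convergence gives $\limsup\FF_{x_j,\tau_j}(A_j)\le\la(A[\eta_0,1])$. If $\rho_j\to\infty$, rescale by $\rho_j^{-1}$. The rescaled parameters $\eta_j(\rho_jx)$ and $\rho_j^{-1}\beta_j(\rho_jx)$ subconverge in $C^1_{\rm loc}(\R^5\setminus\{0\})$ to a constant $\eta\in[\eta_0,1]$ and to $0$. So the rescaled densities converge almost everywhere to that of $A[\eta,0]$. They are dominated by $C|x|^{-4}$, which is locally integrable in $\R^5$. Hence $\limsup\FF_{x_j,\tau_j}(A_j)\le\la(A[\eta,0])$. By Lemmas \ref{cones} and \ref{core},
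\[
\limsup_{j\to\infty}\la(A_j)\le\tfrac14-\tfrac18\eta_0^2 .
\]

Fix a large $j$ and mollify $A_j$ within a compact set. The curvatures of the approximations are uniformly bounded and converge in $L^2$. The first property controls $\FF_{x,\tau}$ for small $\tau$, and the second controls it for all other $\tau$. We obtain a smooth connection with entropy less than $\frac14$.

\emph{The topology.} Let $\Gamma\subset S^5$ be the circle formed by the axis and the point at infinity. Formula \eqref{ansatz} is written in a trivialization over $S^5\setminus\Gamma$. The transition function to a trivialization near the axis is $v$, or equally well $e^{\mathbf i\varphi}v=e^{\mathbf i\varphi}ue^{-\mathbf i\varphi}$. Along the axis $\varphi$ runs from $\pi$ to $0$, so the latter function equals $u$ near infinity and agrees with the parallel trivialization there.

The bundle over $S^5$ is therefore the pullback of the tautological bundle on $\HH P^1=S^4$ by the Pontryagin--Thom map of a framing of $\Gamma$. This framing differs from the coordinate framing by the loop $z\mapsto e^{\mathbf i\varphi}ze^{-\mathbf i\varphi}$, $0\le\varphi\le\pi$, which generates $\pi_1(SO(4))$. The two framings thus represent the two different elements of $\pi_5(S^4)=\mathbb Z_2$. The coordinate framing gives the trivial bundle, since its transition function $u$ extends over $S^5\setminus\Gamma$. As $\pi_5(\HH P^1)\to\pi_5(\HH P^\infty)=\pi_4(Sp(1))$ is an isomorphism, our bundle is nontrivial.
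\end{proof}

The map $\pi_4(Sp(1))\to\pi_4(Sp(N))$ is an isomorphism, so this connection is also essential for $Sp(N)$.

\section{Entropy minimizers}\label{mini}

In this section $G=Sp(N)$ and $\theta<\frac14$, until the proof of Theorem \ref{least}. For a soliton $B$ we set
\[
\gamma(B)=\la(B)-\inf_b\la(B+b)\ge0,
\]
where $b$ ranges over smooth compactly supported $\mathfrak g$-valued one-forms. Our aim is the following.

\begin{prop}\label{main}
If there is an essential connection with entropy less than $\theta$, then there is a nonflat $B\in\Sol_\theta$ with $\gamma(B)=0$.
\end{prop}

\subsection{Lowering the density}
A compactly supported change does not affect the blowdown. So Fatou's lemma gives, for $B\in\Sol_\theta$ and every $b$,
\begin{equation}\label{conebound}
\la(B(0))\le\la(B+b).
\end{equation}
We also note that $\tau^2K_{x,\tau}\to0$ uniformly on compact sets as $|x|^2+\tau\to\infty$. Hence a bounded, compactly supported change of the curvature has a vanishing effect on $\FF_{x,\tau}$ in this limit.

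\begin{lemma}\label{lsc}
The function $\gamma$ is lower semicontinuous on $\Sol_\theta$.
\end{lemma}

\begin{proof}
Let $B_j\to B$ smoothly on compact sets, and fix $b$. Since $\la(B_j)\to\la(B)$, it suffices to show that $\limsup\FF_{x_j,\tau_j}(B_j+b)\le\la(B+b)$ for every sequence $(x_j,\tau_j)$. Put $\rho_j^2=|x_j|^2+\tau_j$. If $\rho_j$ is bounded, this follows from smooth convergence and \eqref{tail}. If $\rho_j\to\infty$ we may discard $b$, and
\[
\FF_{x_j,\tau_j}(B_j)=\FF_{x_j/\rho_j,\,\tau_j/\rho_j^2}\big(B_j(-\rho_j^{-2})\big).
\]
The claim then follows from Proposition \ref{conv-flows}(c) and \eqref{conebound}.
\end{proof}

Suppose that the conclusion of Proposition \ref{main} fails. By Corollary \ref{compact} and Lemma \ref{lsc}, there is then $\delta>0$ such that
\begin{equation}\label{hyp}
\gamma(B)>2\delta\quad\text{for all nonflat }B\in\Sol_\theta .
\end{equation}

\begin{lemma}\label{surgery}
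Assume \eqref{hyp}. Let $A(t)$ be a solution over $T^5$ with maximal time $T<\infty$, all of whose singular points have density at most $\theta$. These points are finite in number; let $\Theta$ be their largest density. For every sufficiently small $w>0$ and every $\kappa>0$, there are $t\in(T-\kappa,T)$ and a smooth connection $\hat A$ on the same bundle such that
\[
\FF_{x,\tau}(\hat A)\le\Theta-\delta\quad\text{for all $x$ and all $\tau\le w$},\qquad\int_{T^5}\big||F_{\hat A}|^2-|F_{A(t)}|^2\big|\le\kappa .
\]
\end{lemma}

\begin{proof}
The singular points are isolated by the first part of Theorem \ref{typeI}. Choose $t_j\to T$ such that, at each singular point $p$, the blowups of $A(t_j)$ at scale $r_j=\sqrt{T-t_j}$ converge to a soliton $B_p$. Choose $b_p$ with $\la(B_p+b_p)\le\Theta-2\delta$. Let $\hat A_j$ be obtained from $A(t_j)$ by adding, near each $p$, the rescaled copy of $b_p$ in the gauge in which the blowups converge. The $L^1$ change in the energy density is $O(r_j)$. It therefore suffices to prove that
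\[
\limsup\FF_{x_j,\tau_j}(\hat A_j)\le\Theta-2\delta
\]
along every subsequence, whenever $\tau_j\to0$. We may assume that $x_j\to p$. If $(p,T)$ is not singular, the limit is zero.

If $(p,T)$ is singular, put $\rho_j^2=|x_j-p|^2+\tau_j$. When $\rho_j/r_j$ is bounded, the limit is at most $\la(B_p+b_p)$. When $\rho_j/r_j\to\infty$, we may discard the modifications and blow up at $(p,T)$ at the scales $\rho_j$. By Proposition \ref{conv-flows}(c) the limit is at most $\la(B'(0))$, where $B'$ is some nonflat soliton of entropy $\Theta(p,T)$. By \eqref{conebound} and \eqref{hyp}, this is at most $\Theta-2\delta$.
\end{proof}

\subsection{Forcing a singularity}
Let $\mathcal P\to T^5$ be the pullback of the nontrivial $Sp(N)$-bundle over $S^5$ by the map which collapses the complement of a ball.

\begin{lemma}\label{force}
There is $e_0>0$ such that no solution on $\mathcal P$ with energy at most $e_0$ exists on a time interval of length $\frac12$.
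\end{lemma}

\begin{proof}
Otherwise Theorem \ref{epsreg} gives connections on $\mathcal P$ with uniformly bounded curvature and energy tending to zero. By Uhlenbeck's theorem $\mathcal P$ then carries a flat connection. Commuting elements of $Sp(N)$ lie in a common maximal torus, so the holonomy can be deformed to the identity, and $\mathcal P$ is trivial. On the other hand, the bundle over $S^5$ represents the nonzero element of $\widetilde{KSp}(S^5)=\mathbb Z_2$. The collapse map is injective on $\widetilde{KSp}$, because the top cell of $T^5$ splits off after suspension. This is a contradiction.
\end{proof}

Let $A$ be essential with $\la(A)<\theta$. Shrink it so that its curvature is supported in $B_\rho$, and extend it by the product connection to a connection $A_0$ on $\mathcal P$. The energy of $A_0$ is $O(\rho)$, and summing over the lattice gives
\begin{equation}\label{initial}
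\FF_{x,\tau}(A_0)\le\la(A)+O(\rho)\quad(\tau\le2),\qquad\FF_{x,\tau}(A_0)=O(\rho)\quad(\tfrac14\le\tau\le2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{typeI}, second part]
Take $A$ from Theorem \ref{test}, $\la(A)<\theta<\frac14$, and $\rho$ small. Every connection close to $A_0$ has energy less than $e_0$ and satisfies $\FF_{x,\tau}<\theta$ for $\tau\le2$. Its flow becomes singular before time $1$ by Lemma \ref{force}, and all densities are less than $\theta$ by \eqref{ham}.
\end{proof}

\subsection{The piecewise flow}

\begin{proof}[Proof of Proposition \ref{main}]
Assume \eqref{hyp}. Fix a positive $\eps<\frac12\min\{\delta,\eps_0,e_0,\theta-\la(A)\}$. Take $\rho$ so small that the energy of $A_0$ and the terms $O(\rho)$ in \eqref{initial} are less than $\eps$.

\emph{Step 1: construction.} Run the flow from $A_0$. Suppose that, after $i-1$ modifications, the current solution has maximal time $T_i\le1$ and largest density $\Theta_i\le\theta$, attained at $x_i$. Apply Lemma \ref{surgery} with $w=w_i\le2^{-i-4}$, and restart the flow from $\hat A$ at the resulting time $t_i\in(t_{i-1},T_i)$. We take $\kappa$ so small that:
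\begin{itemize}
\item $T_i-t_i\le2^{-i}w_i$;
\item the energy changes by at most $2^{-i}\eps$;
\item $\FF_{x,\tau}$ changes by at most $2^{-i}\eps$ for all $x$ and all $\tau\in[w_i,2]$.
\end{itemize}
Stop if the current solution exists beyond time $1$. Denote the resulting piecewise solution by $A(t)$. Its energy is always less than $e_0$.

For $x\in T^5$ and $T'\le2$, consider the function $\Psi(t)=\FF_{x,T'-t}(A(t))$, $t<T'$. It is nonincreasing between modifications. At a time $t_i<T'$ it behaves as follows:
\begin{equation}\label{jumps}
\begin{aligned}
&\text{if $T'\ge t_i+w_i$, then $\Psi$ jumps by at most $2^{-i}\eps$;}\\
&\text{if $T'\le t_i+w_i$, then $\Psi(t_i+)\le\Theta_i-\delta$.}
\end{aligned}
\end{equation}
Since $\Psi(0)\le\theta-\eps$ and $\eps<\delta$, induction gives $\Psi\le\theta$ throughout. In particular $\Theta_{i+1}\le\theta$, so the construction can always be continued.

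For $l<i$, say that $l$ \emph{covers} $i$ if $T_i\le t_l+w_l$. Applying \eqref{jumps} with $(x,T')=(x_i,T_i)$, we see that
\begin{equation}\label{drop}
\Theta_i\le\Theta_l-\delta/2\quad\text{if $l$ is the largest index covering $i$.}
\end{equation}

\emph{Step 2: there are only finitely many modifications.} Suppose not, and let $T_*=\lim t_i=\lim T_i\le1$ and $\Theta_*=\limsup\Theta_i$. Choose $i_0$ with $\Theta_l<\Theta_*+\delta/4$ for all $l\ge i_0$. Restrict $i$ to a subsequence along which $\Theta_i>\Theta_*-\delta/4$ and $x_i\to x_*$. By \eqref{drop}, no $l\ge i_0$ covers any of these $i$. Letting $i\to\infty$ shows that $T_*\ge t_l+w_l$ for all $l\ge i_0$. So \eqref{ham} and \eqref{jumps} give
\begin{gather}
\int_{t_{i_0}}^{T_*}\DD_{x_*,T_*-t}(A(t))\,\frac{dt}{T_*-t}<\infty,\label{finite}\\
\FF_{x_i,T_i-t}(A(t))\ge\Theta_i-\eps\ge\eps_0/2\qquad(t_{i_0}<t<t_i).\label{lower}
\end{gather}

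Put $\rho_i^2=|x_i-x_*|^2+T_*-t_i$. Then $\rho_i\to0$ and $T_i-t_i\le2^{-i}\rho_i^2$. Fix a small $\sigma>0$. The interval $[t_i-2\sigma\rho_i^2,\,t_i-\sigma\rho_i^2]$ has measure at least $\sigma/(1+2\sigma)$ with respect to $dt/(T_*-t)$. By \eqref{finite} it contains a time $s_i$ with $\DD_{x_*,T_*-s_i}(A(s_i))\to0$.

Rescale $A(s_i)$ about $x_*$ by the factor $\rho_i^{-1}$, and pass to a subsequence so that
\[
\frac{x_i-x_*}{\rho_i}\to\bar x,\qquad\frac{T_*-s_i}{\rho_i^2}\to\bar s\in[\sigma,1+2\sigma],\qquad\frac{T_i-s_i}{\rho_i^2}\to\bar\tau\in[\sigma,2\sigma].
\]
Note that $|\bar x|^2+\bar s\ge1$. By Lemma \ref{PS}(b), the Gaussian integrals of the rescaled connections subconverge to those of $B(-\bar s)$ for some $B\in\Sol_\theta$. Then \eqref{lower} and \eqref{decay} give
\[
\frac{\eps_0}2\le\FF_{\bar x,\bar\tau}(B(-\bar s))\le C_\theta^2\,\bar\tau^2\int\frac{K_{\bar x,\bar\tau}}{(|x|^2+\bar s)^2}\,dx\le C\sigma^2 ,
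\]
where $C$ depends only on $C_\theta$. This is false for small $\sigma$.

\emph{Step 3: conclusion.} We claim that every $T_i$ is less than $\frac12$. If $l$ covers $i$, then $T_l>T_i-w_l$. So if some $T_i\ge\frac12$, passing repeatedly to a covering index leads to an uncovered index $k$ with $T_k\ge\frac12-\sum w_l\ge\frac14$. By \eqref{jumps} and \eqref{initial},
\[
\eps_0\le\Theta_k\le\FF_{x_k,T_k}(A_0)+\eps<2\eps,
\]
which is false. This proves the claim. The last solution in the construction therefore exists on $[\frac12,1]$ and has energy less than $e_0$, contradicting Lemma \ref{force}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{stable}]
By Theorem \ref{test} and Proposition \ref{main}, for some $\theta<\frac14$ the set of nonflat $B\in\Sol_\theta$ with $\gamma(B)=0$ is nonempty. It is compact by Corollary \ref{compact} and Lemma \ref{lsc}, so it has an element $B_*$ of least entropy. This soliton is asymptotically conical and satisfies (a).

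If an essential connection $A$ had $\la(A)<\la(B_*)$, then Proposition \ref{main}, applied with a value of $\theta$ between the two, would contradict the choice of $B_*$. This proves (b).

Finally, $B_*$ has bounded curvature by \eqref{decay} and is not cylindrical by Lemma \ref{basic}. An $\FF$-unstable soliton with these properties has a compactly supported variation which strictly lowers its entropy; see \cite[Theorem 1.2]{KS1} and \cite{CZ}. So (a) implies that $B_*$ is $\FF$-stable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{least}]
Theorem \ref{stable} provides a nonflat $Sp(1)$-soliton of entropy $\theta<\frac14$. Through the isometric embedding $\Imm\HH\subset\mathfrak g$ it is a $G$-soliton with the same entropy. By Corollary \ref{compact}, the nonflat $G$-solitons of entropy at most $\theta$ form a compact set of asymptotically conical connections, on which $\la$ is continuous. So $\la$ attains its minimum.
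\end{proof}

\begin{proof}[Proof of Corollary \ref{which}]
For $n\ge5$ and $G$ nonabelian, take the product of the soliton of Theorem \ref{least} with $\R^{n-5}$. For $n\le4$, solitons of finite entropy are flat by \eqref{poho}. If $G$ is abelian, the curvature of $B(t)$ solves the linear heat equation. Then $|F|^2(x,-1)\le\tau^{-2}\FF_{x,\tau}(B(-1-\tau))\le\tau^{-2}\la(B)$ for all $\tau>0$, and so $F=0$.
\end{proof}

\end{document}
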